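\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tu}{\tilde u}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Uniqueness of weak solutions by nonlinear gradient noise]
{Uniqueness of weak solutions to conservation laws with nonlinear gradient noise}
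\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that nonlinear gradient noise can take the place of the entropy condition
for scalar conservation laws. In any dimension, bounded adapted weak solutions of
the It\^o form of $du+\nabla\cdot f(u)\,dt+\nabla\sigma(u)\circ d\beta=0$ are unique
if and only if $f$ is affine on every interval on which $\sigma$ is affine. The zero
noise limit then selects the Kru\v{z}kov solution. In one dimension we also treat
fluxes that are random and merely measurable in space.
\end{abstract}
\maketitle

\section{Introduction}

We study stochastic scalar conservation laws of the form
\begin{equation}\label{eq:strat}
\begin{aligned}
du+\nabla\cdot f(u)\,dt+\sum_{i=1}^d\D_{x_i}\sigma(u)\circ d\beta^i(t)&=0
\quad\text{on }(0,T)\times\T^d,\\
u(0,x)&=\xi(x),
\end{aligned}
\end{equation}
where $\beta$ is a $d$-dimensional Brownian motion, and $f:\R\to\R^d$ and
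$\sigma:\R\to\R$ are of class $C^2$. The equation is understood in its It\^o form,
in the sense of distributions, and no entropy condition is imposed
(Definition~\ref{def:weak} and Remark~\ref{rem:meaning}). Our main result,
Theorem~\ref{thm:main}, is that bounded adapted solutions are unique precisely when
$f$ is affine on every interval on which $\sigma$ is affine. Thus
$\sigma(r)=\lambda r^2$ restores uniqueness for every flux, however small
$\lambda>0$ is. As $\lambda\to0$, the solutions converge to the entropy solution of
the deterministic equation (Corollary~\ref{cor:selection}).

For $\sigma=0$ and nonlinear $f$, weak solutions are not unique. One selects a
solution by prescribing the sign of the entropy production, either for all convex
entropies \cite{Kru70} or, for strictly convex fluxes in one dimension, for a single
strictly convex one \cite{Pan94,DOW04}. Flandoli, Gubinelli and Priola \cite{FGP10}
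found that the noise $\nabla u\circ d\beta$ restores the uniqueness of bounded weak
solutions for linear transport equations with irregular drift, and they raised the
problem of obtaining such an effect for nonlinear equations. Their noise cannot do
this for a conservation law, since it is removed by the substitution
$u(t,x)=v(t,x-\beta(t))$; see also \cite{Fla11}. This leaves the question whether
some other noise of transport type, which like theirs dissipates nothing along
smooth solutions, makes the entropy condition superfluous. The noise in
\eqref{eq:strat} is of this type: smooth solutions conserve $\int\eta(u)\,dx$ for
every $\eta$.

The closest positive answer that we know of is due to Gess and Maurelli \cite{GM18}.
They proved that linear transport noise restores the uniqueness of \emph{entropy}
solutions for certain fluxes which are irregular in space. The theory of nonlinear
gradient noise was initiated by Lions, Perthame and Souganidis \cite{LPS13}, and
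probabilistic approaches were developed in \cite{GSm19,DG20,FG24}. Such noise is
also known to improve regularity \cite{GS17,GG19}. The uniqueness theorems in these
works concern entropy, kinetic or viscosity solutions. Entropy inequalities can be
derived from the weak formulation when a true diffusion provides Sobolev regularity,
as in \cite{Car99} or \cite[Section~5]{DG20}, but \eqref{eq:strat} has no such
diffusion. For $d=1$ and $f=0$ the primitive of $u$ solves a monotone equation. This
structure was used for the stochastic curve shortening flow in \cite{ESR12,GR17},
and it is lost when a general flux is added. Finally, uniqueness by noise has been
obtained for some active scalar equations \cite{CM23,BGM24}, by means of an
infinite-dimensional Kraichnan noise that is rough in space. To the best of our
knowledge, uniqueness of weak solutions to \eqref{eq:strat} was not known for a
general flux, even if $d=1$.

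Our starting point is the doubling of variables of Dareiotis and Gess \cite{DG20}.
There, the It\^o corrections of two solutions and their cross variation combine into
the square $|\sigma'(r)-\sigma'(\tilde r)|^2$, an error term which is small enough
to be controlled. We use this square also as a source of coercivity. If two
solutions are compared in $W^{-1}_2$, for which no entropy inequality is needed, the
same three terms add up to $-\int\Gamma(u,\tu)\,dx$ or less, where
\begin{equation}\label{eq:Gamma}
\Gamma(r,\tilde r):=(r-\tilde r)\int_{\tilde r}^r|\sigma'(k)|^2dk
-|\sigma(r)-\sigma(\tilde r)|^2
=\frac12\int_{\tilde r}^r\!\int_{\tilde r}^r|\sigma'(k)-\sigma'(l)|^2\,dk\,dl .
\end{equation}
This quantity is familiar from compensated compactness \cite{Tar79}. It is at most
of order $|r-\tilde r|^4$, so it cannot absorb $|f(r)-f(\tilde r)|^2$. We therefore
compare $u$ only with constants $k$. The linear part of $f$ at $k$ generates
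translations, which preserve the $W^{-1}_2$ norm, and the square of the remainder is
of order $|u-k|^4$. If $\sigma''(k)\neq0$, this suffices to show that the linear
equation solved by $u-k$ is stable under smoothing of its coefficients. It then
inherits Kato's inequality, which is the entropy inequality at the level $k$. The
use of $W^{-1}_2$ for degenerate equations with measurable coefficients goes back to
Brezis and Crandall \cite{BC79}, and the idea that entropy inequalities come for
free at non-degenerate levels is due to Carrillo \cite{Car99}.

Section~\ref{sec:main} contains the definitions and the main theorem. Kato's
inequality is proved in Section~\ref{sec:aux}. Sections~\ref{sec:stab}
and~\ref{sec:approx} treat the stability and the existence of entropy solutions.
These two facts are known in other formulations \cite{LPS13,GSm19}, and we prove
them in the form that we need. The main theorem is proved in
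Section~\ref{sec:proof}. In Section~\ref{sec:1d} we show that for $d=1$ the flux may
be random and need not have any regularity in space.

\subsection{Notation}
Let $(\Omega,\cF,(\cF_t)_{t\in[0,T]},\mathbb P)$ satisfy the usual conditions and
let $\beta$ be a $d$-dimensional $(\cF_t)$-Wiener process. The filtration may be
larger than that of $\beta$. The set $\Omega_T=\Omega\times[0,T]$ carries the
predictable $\sigma$-algebra, and $\T^d=\R^d/\mathbb Z^d$. The spaces $L_p$ and
$W^j_2$ are taken over $\T^d$ unless we indicate otherwise, and $\la\cdot,\cdot\ra$,
$\|\cdot\|$ are the inner product and the norm of $L_2$. A dot marks the subspace of
elements with mean zero. On $\dot W^{-1}_2$ we use the norm
$\|z\|_{-1}=\|(-\Delta)^{-1/2}z\|$, with inner product $(\cdot,\cdot)_{-1}$. Test
functions $\phi$ belong to $C^\infty(\T^d)$. Constants $N$ may change from line to
line.

Let $\rho_\delta$ be a smooth, even, non-negative mollifier on $\R$ supported in
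$(-\delta,\delta)$. Let $\varrho_\eps$ be the periodisation of
$c_d\,\eps^{-d}\exp(-\sqrt{1+|x/\eps|^2})$, normalised to have integral one. Then
\begin{equation}\label{eq:kernel}
|\Delta\varrho_\eps|\le N(d)\,\eps^{-2}\varrho_\eps .
\end{equation}
For $p,h\in L_2(\Omega_T;L_2)$ and $q\in L_2(\Omega_T;L_2^d)$ we set
\[
I_{s,t}(p,q,h;\phi):=\int_s^t\Big(\frac12\la p,\Delta\phi\ra+\la q,\nabla\phi\ra\Big)d\tau
+\sum_{i=1}^d\int_s^t\la h,\D_{x_i}\phi\ra\,d\beta^i(\tau).
\]
Once constants $b_0\in\R^d$ and $c_0\in\R$ have been fixed, we abbreviate
$I^0_{s,t}(y;\phi):=I_{s,t}(c_0^2y,b_0y,c_0y;\phi)$. For a function $g$ on $\R$ and
$k\in\R$ we write $[g]_k(r):=g(r\vee k)-g(k)$.

\section{Formulation and main results}\label{sec:main}

With $\Psi(r):=\int_0^r|\sigma'(k)|^2dk$, the It\^o form of \eqref{eq:strat} reads
\begin{equation}\label{eq:ito}
du=\Big(\frac12\Delta\Psi(u)-\nabla\cdot f(u)\Big)dt-\nabla\sigma(u)\cdot d\beta(t),
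\qquad u(0)=\xi .
\end{equation}
For $\nu\in[0,1]$ we denote by $\cP_\nu(\sigma,\xi)$ the same problem with $\Psi$
replaced by $\Psi_\nu(r):=\Psi(r)+\nu r$. The case $\nu>0$ serves only to construct
solutions. The following assumption is in force until the end of
Section~\ref{sec:proof}.

\begin{assumption}\label{as:main}
We have $f\in C^2(\R;\R^d)$ and $\sigma\in C^2(\R)$. Initial conditions are
$\cF_0$-measurable and belong to $L_\infty(\Omega\times\T^d)$.
\end{assumption}

\begin{definition}\label{def:weak}
A \emph{weak solution} of $\cP_\nu(\sigma,\xi)$ is a continuous adapted
$W^{-1}_2$-valued process $u$ with the following two properties.
\begin{enumerate}[(i)]
\item There is a constant $M$ such that almost surely $\|u(t)\|_{L_\infty}\le M$ for
all $t\in[0,T]$.
\item For all $\phi$ and $t\in[0,T]$, almost surely,
\[
\la u(t),\phi\ra=\la\xi,\phi\ra+I_{0,t}\big(\Psi_\nu(u),f(u),\sigma(u);\phi\big).
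\]
\end{enumerate}
\end{definition}

The continuity is no restriction. If $u\in L_\infty(\Omega_T\times\T^d)$ satisfies
(ii) for almost all $t$, then the right-hand side of (ii) defines a version of $u$
that is continuous in $W^{-2}_2$. This version satisfies (i), and hence it is
continuous in $W_2^{-1}$.

\begin{remark}\label{rem:meaning}
As in \cite{DG20,FG24}, the It\^o form is our definition of \eqref{eq:strat}. It
follows from the Stratonovich form whenever $\sigma(u)$ obeys the chain rule up to a
defect that has zero covariation with $\beta$. No sign or bound is asked of this
defect. For instance, let $u$ be adapted and bounded by $M$, and suppose that
$\chi=1_{u>r}$ solves
\[
d\chi+f'(r)\cdot\nabla\chi\,dt+\sigma'(r)\nabla\chi\circ d\beta=\D_r\mathfrak m
\]
with a finite \emph{signed} measure $\mathfrak m$ carried by $|r|\le M$ (compare the
quasi-solutions of \cite{GS17}). This equation is linear in $\chi$, its It\^o
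correction is $\frac12|\sigma'|^2\Delta\chi$, and integration in $r$ gives
\eqref{eq:ito}. Without noise this class contains all bounded weak solutions of
bounded variation, and in particular the non-entropic shocks.

On the other hand, it would not be enough to require that
$\int\la\sigma(u),\nabla\phi\ra\circ d\beta$ exists and that \eqref{eq:strat} holds
with this integral. A jump of fixed size, moved back and forth by $\beta$ according
to the Rankine--Hugoniot relation, has that property for every $\sigma$. Unless
$\sigma$ is affine across the jump, its entropy production has a martingale part,
and it does not solve \eqref{eq:ito}.
\end{remark}

If $u$ is a smooth solution of \eqref{eq:ito}, then $(u-k)^+$ satisfies the same
equation with $[\Psi]_k$, $[f]_k$, $[\sigma]_k$ in place of $\Psi$, $f$, $\sigma$.
For a weak solution of $\cP_\nu(\sigma,\xi)$ we measure the failure of this identity
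by
\[
m^k_{s,t}(\phi):=\la(u(s)-k)^+-(u(t)-k)^+,\phi\ra
+I_{s,t}\big([\Psi_\nu]_k(u),[f]_k(u),[\sigma]_k(u);\phi\big).
\]

\begin{definition}\label{def:entropy}
A level $k\in\R$ is \emph{admissible} for a weak solution $u$ if
$m^k_{s,t}(\phi)\ge0$ almost surely, whenever $0\le s\le t\le T$ and $\phi\ge0$. An
\emph{entropy solution} is a weak solution for which all levels are admissible.
\end{definition}

\begin{theorem}\label{thm:main}
Let $d\ge1$ and let Assumption~\ref{as:main} hold. The following are equivalent.
\begin{enumerate}[(i)]
\item The flux $f$ is affine on every interval on which $\sigma$ is affine.
\item Every weak solution of \eqref{eq:ito} is an entropy solution.
\item For every $\xi$, equation \eqref{eq:ito} has exactly one weak solution.
\end{enumerate}
If they hold, then the weak solutions $u,\tu$ with initial conditions
$\xi,\tilde\xi$ satisfy
\begin{equation}\label{eq:contraction}
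\sup_{t\le T}\E\|(u(t)-\tu(t))^+\|_{L_1}\le\E\|(\xi-\tilde\xi)^+\|_{L_1}.
\end{equation}
\end{theorem}

To state the selection result, let
$\omega_\xi(\eps):=\sup_{|y|\le\eps}\E\|\xi(\cdot+y)-\xi\|_{L_1}$. This tends to
zero with $\eps$.

\begin{corollary}\label{cor:selection}
Suppose that (i) holds and that $\xi$ is deterministic with $|\xi|\le M$. For
$\lambda>0$ let $u^\lambda$ be any weak solution of $\cP_0(\lambda\sigma,\xi)$, and
let $\bar u$ be the Kru\v{z}kov solution of $\D_t\bar u+\nabla\cdot f(\bar u)=0$,
$\bar u(0)=\xi$. Then
\[
\E\|u^\lambda(t)-\bar u(t)\|_{L_1}
\le N(d)\,\omega_\xi\Big(\lambda\sqrt t\max_{|r|\le M}|\sigma'(r)|\Big),
\qquad t\in[0,T].
\]
\end{corollary}

We use that the same function $\sigma$ acts in all directions. We do not know
whether an analogous theorem holds for
$\sum_i\D_{x_i}\sigma^i(u)\circ d\beta^i$ with unrelated functions $\sigma^i$.

\section{Auxiliary results}\label{sec:aux}

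We rely on two standard facts. Let $V\subset H\subset V^*$ be a Gelfand triple of
separable Hilbert spaces.
\begin{enumerate}
\item[(E)] Let $A:\Omega_T\times V\to V^*$ and $B:\Omega_T\times V\to H^d$ be
predictable and uniformly Lipschitz on $V$, with $A(0)$ and $B(0)$ bounded. Suppose
that for some $\kappa>0$
\[
2\,{}_{V^*}\la A(v)-A(\tilde v),v-\tilde v\ra_V+\|B(v)-B(\tilde v)\|_{H^d}^2
\le-\kappa\|v-\tilde v\|_V^2+N\|v-\tilde v\|_H^2 .
\]
Then for every $\cF_0$-measurable initial value in $L_2(\Omega;H)$ the equation
$dv=A(v)\,dt+B(v)\cdot d\beta$ has a continuous adapted $H$-valued solution that
belongs to $L_2(\Omega_T;V)$. See \cite{KR79} or \cite[Theorem~4.2.4]{LR15}.
\item[(I)] Let $v\in L_2(\Omega_T;V)$, $v(0)\in L_2(\Omega;H)$ and
$dv=v^*dt+g\cdot d\beta$, where $v^*\in L_2(\Omega_T;V^*)$ and
$g\in L_2(\Omega_T;H^d)$. Then $v\in L_2(\Omega;C([0,T];H))$ and It\^o's formula
holds for $\|v\|_H^2$ \cite[Theorem~4.2.5]{LR15}. If $V=W^1_2$ and $H=L_2$, it also
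holds for $\la\eta(v),\phi\ra$, for all $\eta\in C^2(\R)$ with bounded $\eta''$
\cite{Kry13}.
\end{enumerate}
In the case $V=\dot L_2$, $H=\dot W^{-1}_2$ we use the following consequences of
Parseval's identity. For $z\in\dot L_2$, $p,h\in L_2$, $q\in L_2^d$ and any constant
$b_0\in\R^d$,
\begin{equation}\label{eq:parseval}
(\Delta p,z)_{-1}=-\la p,z\ra,\qquad
\sum_{i=1}^d\|\D_{x_i}h\|_{-1}^2\le\|h\|^2,\qquad
|(\nabla\cdot q,z)_{-1}|\le\|q-b_0z\|\,\|z\|_{-1}.
\end{equation}
The last bound uses that $(b_0\cdot\nabla z,z)_{-1}=0$.

\begin{remark}\label{rem:lsc}
For $\phi\ge0$ and $v\in L_2$, the number $\la v^+,\phi\ra$ is the supremum of
$\la v,\zeta\phi\ra$ over smooth $\zeta$ with $0\le\zeta\le1$. Hence it is lower
semicontinuous in $v$ with respect to convergence in $W^{-1}_2$.
\end{remark}

The rest of this section concerns the linear equation
\begin{equation}\label{eq:linear}
dw=\Big(\frac12\Delta(aw)-\nabla\cdot(bw)\Big)dt-\nabla(cw)\cdot d\beta ,
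\end{equation}
whose coefficients are only measurable and whose parabolicity $a-c^2$ may vanish.

\begin{assumption}\label{as:linear}
The functions $a,c:\Omega_T\times\T^d\to\R$ and $b:\Omega_T\times\T^d\to\R^d$ are
bounded and measurable, and there are constants $b_0\in\R^d$, $c_0\in\R$, $K>0$ with
\begin{equation}\label{eq:structure}
|b-b_0|^2+|c-c_0|^2\le K(a-c^2).
\end{equation}
The process $w\in L_2(\Omega_T;L_2)$ is adapted, continuous in $W^{-1}_2$, and
solves \eqref{eq:linear} in the sense of distributions.
\end{assumption}

\begin{lemma}\label{lem:approx}
Let Assumption~\ref{as:linear} hold, let $s\in[0,T)$, and suppose that
$w(s)\in L_2(\Omega;L_2)$. There are continuous adapted $L_2$-valued processes $v_n$
on $[s,T]$ such that for each $t\in[s,T]$, almost surely,
\begin{enumerate}[(i)]
\item $v_n(t)\to w(t)$ in $W^{-1}_2$;
\item $\la v_n^+(t),1\ra\le\la w^+(s),1\ra$;
\item for each $\phi\ge0$, with random variables $R_n$ that tend to zero in
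$L_2(\Omega)$,
\[
\la v_n^+(t)-w^+(s),\phi\ra\le I_{s,t}(aw^+,bw^+,cw^+;\phi)
+I^0_{s,t}(v_n^+-w^+;\phi)+R_n .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: construction.} Write $g^{(n)}=\varrho_{1/n}*g$. By dominated
convergence,
\[
\epsilon_n:=\E\int_0^T\big\|(|a^{(n)}-a|+|b^{(n)}-b|+|c^{(n)}-c|)\,w\big\|^2dt\to0 .
\]
Choose $\nu_n\in(0,1]$ with $\nu_n\to0$ and $\epsilon_n/\nu_n\to0$. Set
\[
a_n=a^{(n)}+\nu_n,\qquad b_n=b^{(n)},\qquad c_n=c^{(n)},\qquad\gamma_n=a_n-c_n^2,
\]
and $r_n=(|a_n-a|+|b_n-b|+|c_n-c|)\,|w|$. Then
\begin{equation}\label{eq:rn}
\nu_n^{-1}\,\E\int_0^T\|r_n\|^2dt\le N(\epsilon_n/\nu_n+\nu_n)\to0 .
\end{equation}
Jensen's inequality gives $\gamma_n\ge\nu_n+(a-c^2)^{(n)}$. Applying it also to
\eqref{eq:structure}, and writing $a_n-c_0^2=\gamma_n+(c_n+c_0)(c_n-c_0)$, we find
\begin{equation}\label{eq:gamman}
\gamma_n\ge\nu_n,\qquad|a_n-c_0^2|+|b_n-b_0|+|c_n-c_0|\le N\sqrt{\gamma_n},
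\end{equation}
with $N$ independent of $n$. The new coefficients have bounded spatial gradients.
Therefore every $v\in W^1_2$ satisfies, pointwise almost everywhere,
\begin{equation}\label{eq:Q}
Q_n(v):=-\nabla v\cdot\nabla(a_nv)+2v\,b_n\cdot\nabla v+|\nabla(c_nv)|^2
\le-\frac{\nu_n}2|\nabla v|^2+N_nv^2 .
\end{equation}
By (E) with $V=W^1_2$ and $H=L_2$, equation \eqref{eq:linear} with the coefficients
$a_n,b_n,c_n$ has a solution $v_n$ on $[s,T]$ with $v_n(s)=w(s)$.

\emph{Step 2: convergence.} The difference $z=v_n-w$ has mean zero and $z(s)=0$. By
(I) and \eqref{eq:parseval}, for almost all $t$,
\begin{align*}
\frac d{dt}\E\|z\|_{-1}^2\le\E\Big[&-\la z,a_nz+(a_n-a)w\ra+\|c_nz+(c_n-c)w\|^2\\
&+2\|z\|_{-1}\|(b_n-b_0)z+(b_n-b)w\|\Big].
\end{align*}
The first line in the brackets is at most
$-\|\sqrt{\gamma_n}z\|^2+N\|z\|\|r_n\|+\|r_n\|^2$. By \eqref{eq:gamman}, the second
is at most $N\|z\|_{-1}(\|\sqrt{\gamma_n}z\|+\|r_n\|)$, and
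$\|z\|\le\nu_n^{-1/2}\|\sqrt{\gamma_n}z\|$. Young's inequality yields
\[
\frac d{dt}\E\|z\|_{-1}^2+\frac12\E\|\sqrt{\gamma_n}z\|^2
\le N\E\|z\|_{-1}^2+N\nu_n^{-1}\E\|r_n\|^2 .
\]
By Gronwall's lemma and \eqref{eq:rn},
\begin{equation}\label{eq:conv}
\sup_{t\in[s,T]}\E\|v_n(t)-w(t)\|_{-1}^2
+\E\int_s^T\|\sqrt{\gamma_n}(v_n-w)\|^2dt\to0 .
\end{equation}
We pass to a subsequence along which these numbers are summable. This gives (i).

\emph{Step 3: the inequalities.} Let $\eta_\delta$ vanish on $(-\infty,0]$ and
satisfy $\eta_\delta''(r)=\rho_\delta(r-\delta)$. By (I), for $v=v_n$,
\begin{align*}
d\la\eta_\delta(v),\phi\ra
={}&\Big\la\eta_\delta'(v)\Big(b_nv-\frac12\nabla(a_nv)\Big),\nabla\phi\Big\ra dt
+\frac12\la\eta_\delta''(v)Q_n(v),\phi\ra\,dt\\
&-\la\eta_\delta'(v)\nabla(c_nv),\phi\ra\cdot d\beta .
\end{align*}
By \eqref{eq:Q} we have $\eta''_\delta(v)Q_n(v)\le N_n\delta$. Moreover
$\eta_\delta'(v)\to1_{v>0}$ boundedly as $\delta\to0$, and
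$1_{v>0}\nabla(gv)=\nabla(gv^+)$ for smooth $g$. Hence, for $\phi\ge0$,
\[
\la v_n^+(t)-w^+(s),\phi\ra\le I_{s,t}(a_nv_n^+,b_nv_n^+,c_nv_n^+;\phi).
\]
The choice $\phi=1$ gives (ii). Next,
\[
a_nv_n^+-aw^+-c_0^2(v_n^+-w^+)=(a_n-c_0^2)(v_n^+-w^+)+(a_n-a)w^+ .
\]
The right-hand side is bounded in modulus by $N\sqrt{\gamma_n}|v_n-w|+r_n$, which
tends to zero in $L_2(\Omega\times[s,T]\times\T^d)$ by \eqref{eq:rn} and
\eqref{eq:conv}. The same holds with $(b_n,b,b_0)$ or $(c_n,c,c_0)$ in place of
$(a_n,a,c_0^2)$. This proves (iii).
\end{proof}

We do not know that $v_n\to w$ strongly on the set where $a=c^2$. To remove the term
$I^0$, we restart the approximation along a fine partition.

\begin{lemma}[Kato's inequality]\label{lem:kato}
Let Assumption~\ref{as:linear} hold.
\begin{enumerate}[(a)]
\item If $w(0)\in L_2(\Omega;L_2)$ and $w(0)\le0$, then almost surely $w(t)\le0$, as
a distribution, for all $t$.
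\item If almost surely $\|w(t)\|_{L_\infty}\le M$ for all $t$, then for all $s\le t$
and $\phi\ge0$, almost surely,
\[
\la w^+(t)-w^+(s),\phi\ra\le I_{s,t}(aw^+,bw^+,cw^+;\phi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:approx} (i), (ii) with $s=0$ and from the
continuity of $w$.

For (b), put $e(t)=\la w^+(t),1\ra\in[0,M]$. By Lemma~\ref{lem:approx} (i), (ii) and
Remark~\ref{rem:lsc}, we have $e(\tau')\le e(\tau)$ almost surely whenever
$\tau\le\tau'$. Let $s=t_0<\dots<t_J=t$ be a uniform partition with step $\ell$, and
let $v_{n,j}$ be the processes of Lemma~\ref{lem:approx} started at $t_j$. Set
$y_n=v_{n,j}^+-w^+$ on $(t_j,t_{j+1}]$. Then $\|y_n\|_{L_1}\le2M$.

Let $\tau\in(t_j,t_{j+1}]$ and let $\psi$ be smooth with $|\psi|\le1$. We have
\[
\la v_{n,j}^+(\tau),\psi\ra\le e(t_j)-\la v_{n,j}^+(\tau),1-\psi\ra .
\]
Remark~\ref{rem:lsc} now gives
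$\limsup_n\la y_n(\tau),\psi\ra\le e(t_j)-e(\tau)$. Since the same is true for
$-\psi$, almost surely
\[
\limsup_{n\to\infty}|\la y_n(\tau),\psi\ra|\le e(t_j)-e(t_{j+1}).
\]
We apply this to constant multiples of the derivatives of $\phi$. It\^o's isometry
and the reverse Fatou lemma show that
\begin{equation}\label{eq:I0}
\limsup_{n\to\infty}\E|I^0_{s,t}(y_n;\phi)|^2
\le N\ell\,\E\sum_j\big(e(t_j)-e(t_{j+1})\big)^2\le N\ell M^2,
\end{equation}
with $N$ independent of $\ell$. Let $D$ be the left-hand side of the asserted
inequality minus its right-hand side. Summing Lemma~\ref{lem:approx} (iii) over $j$
gives
\[
D\le\sum_j\la w^+(t_{j+1})-v_{n,j}^+(t_{j+1}),\phi\ra+I^0_{s,t}(y_n;\phi)+R_n',
\]
where $R_n'\to0$ in $L_2(\Omega)$. The positive part of each term in the sum is
bounded, and it tends to zero almost surely by Remark~\ref{rem:lsc}. Together with
\eqref{eq:I0} this yields $\E D^+\le NM\sqrt\ell$. As $\ell$ is arbitrarily small,
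$D\le0$ almost surely.
\end{proof}

\begin{remark}\label{rem:linearise}
If $u$ solves $\cP_\nu(\sigma,\xi)$ and $k\in\R$, then $w=u-k$ and $-w$ solve
\eqref{eq:linear} with
\[
a=\int_0^1\Psi_\nu'(k+\theta w)\,d\theta,\qquad
b=\int_0^1f'(k+\theta w)\,d\theta,\qquad
c=\int_0^1\sigma'(k+\theta w)\,d\theta .
\]
As in \eqref{eq:Gamma},
\begin{equation}\label{eq:variance}
a-c^2=\nu+\frac12\int_0^1\!\int_0^1
|\sigma'(k+\theta w)-\sigma'(k+\theta'w)|^2\,d\theta\,d\theta' .
\end{equation}
Also $(aw^+,bw^+,cw^+)=([\Psi_\nu]_k(u),[f]_k(u),[\sigma]_k(u))$. Hence, by
Lemma~\ref{lem:kato} (b), the level $k$ is admissible for a weak solution as soon as
these coefficients satisfy \eqref{eq:structure}.
\end{remark}

\begin{remark}\label{rem:m}
Let $u$ be a weak solution bounded by $M$. The quantity $m^k_{s,t}(\phi)$ is
additive in $(s,t)$, linear in $\phi$, and continuous in $k$ with values in
$L_2(\Omega)$. It vanishes for $|k|\ge M$. In particular, the admissible levels form
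a closed set which contains $\{|k|\ge M\}$. If $k$ is admissible and $\phi\ge0$,
then
\begin{equation}\label{eq:mbound}
0\le m^k_{s,t}(\phi)\le\|\phi\|_{L_\infty}m^k_{s,t}(1)\le2M\|\phi\|_{L_\infty}.
\end{equation}
In this case $t\mapsto m^k_{0,t}(\phi)$ has a non-decreasing right-continuous
modification, given for $t<T$ by its right limits along the rationals. Indeed, such
a limit is almost surely at least $m^k_{0,t}(\phi)$ by admissibility. It is at most
$m^k_{0,t}(\phi)$ because the paths are upper semicontinuous, by
Remark~\ref{rem:lsc}.
\end{remark}

\section{Stability of entropy solutions}\label{sec:stab}

\begin{theorem}\label{thm:stab}
Let $u$ and $\tu$ be entropy solutions of $\cP_\nu(\sigma,\xi)$ and
$\cP_{\tilde\nu}(\tilde\sigma,\tilde\xi)$, with the same flux $f$ and both bounded
by $M$. Set
\[
\Lambda:=\nu+\tilde\nu+\max_{|r|\le M}|\sigma'(r)-\tilde\sigma'(r)|^2 .
\]
\begin{enumerate}[(i)]
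\item If $\Lambda=0$, then \eqref{eq:contraction} holds.
\item If $\xi=\tilde\xi$, then
$\E\|u(t)-\tu(t)\|_{L_1}\le N(d)\,\omega_\xi(\sqrt{t\Lambda})$ for all $t\in[0,T]$.
\end{enumerate}
\end{theorem}

The proof combines the cancellation and the Gronwall argument of
\cite[Section~4]{DG20} with the kinetic form of the doubling of variables
\cite{Per98}.

\begin{proof}
\emph{Step 1: regularisation.} Fix $\eps>0$ and $\delta\in(0,1)$. In this step and
the next, constants may depend on them and on the data. Let
$\chi(t,y,k)=1_{u(t,y)>k}$, and let $\mathcal M$ denote convolution in $(y,k)$ with
$\varrho_\eps\otimes\rho_\delta$. As functions of $(x,r)\in\T^d\times\R$, define
\[
X=\mathcal M\chi,\qquad
\alpha=\frac12\Delta\mathcal M(\Psi_\nu'\chi)-\nabla\cdot\mathcal M(f'\chi),\qquad
\theta=-\nabla\mathcal M(\sigma'\chi),
\]
\[
S_{s,t}=\int_s^t\alpha\,d\tau+\int_s^t\theta\cdot d\beta,\qquad
\mu_{s,t}(x,r)=\int_\R\rho_\delta(r-k)\,m^k_{s,t}\big(\varrho_\eps(x-\cdot)\big)\,dk .
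\]
The functions $\alpha$ and $\theta$ are bounded together with their derivatives in
$(x,r)$, and $\alpha,\theta,\mu$ vanish for $|r|>M+1$. We take all stochastic
integrals in a Sobolev space of high order over $\T^d\times(-M-2,M+2)$, so that
$S_{s,t}$ and $\mu_{s,t}$ are continuously differentiable in $(x,r)$. Since
$\D_k[g]_k(u)=-g'(k)\chi$, the stochastic Fubini theorem and
Definition~\ref{def:entropy} give, almost surely,
\begin{equation}\label{eq:kinetic}
X(t)-X(s)=S_{s,t}+\D_r\mu_{s,t},\qquad\mu_{s,t}\ge0 .
\end{equation}
We mark the corresponding objects for $\tu$ by a tilde and put $Y=1-\tilde X$. Then
$\D_rX\le0\le\D_rY$, and $XY$ vanishes for $|r|>M+1$. Finally,
\[
|\D_r\mu_{s,t}|+|\D_r\tilde\mu_{s,t}|\le
U_{s,t}:=\int_\R|\rho_\delta'(r-k)|\,(m^k_{s,t}+\tilde m^k_{s,t})
\big(\varrho_\eps(x-\cdot)\big)\,dk .
\]
Here $U$ is non-negative and additive in $(s,t)$, and $U_{0,T}\le N$ by
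\eqref{eq:mbound}.

\emph{Step 2: a product rule.} Let $0=t_0<\dots<t_J=t$ be a uniform partition with
step $\ell$. Write $S_j=S_{t_j,t_{j+1}}$, and similarly for the other increments.
We have
\[
(XY)(t_{j+1})-(XY)(t_j)
=(S_j+\D_r\mu_j)\,Y(t_{j+1})-X(t_j)\,(\tilde S_j+\D_r\tilde\mu_j).
\]
After integration by parts in $r$, the terms containing $\mu_j$ and $\tilde\mu_j$
are non-positive. In what remains we insert
$Y(t_{j+1})=Y(t_j)-\tilde S_j-\D_r\tilde\mu_j$, and we obtain
\[
\E\int_{x,r}\big((XY)(t)-(XY)(0)\big)\le
\int_{x,r}\E\sum_j\big(S_jY(t_j)-X(t_j)\tilde S_j-S_j\tilde S_j
-S_j\,\D_r\tilde\mu_j\big).
\]
The following bounds are uniform in $(x,r)$. First,
\[
\E\sum_j|S_j\,\D_r\tilde\mu_j|\le N\E\max_j|S_j|
\le N\Big(\sum_j\E|S_j|^4\Big)^{1/4}\le N\ell^{1/4}.
\]
Second, by It\^o's isometry,
$\E\sum_jS_j\tilde S_j=\E\int_0^t\theta\cdot\tilde\theta\,d\tau+O(\ell^{1/2})$.
Third, the martingale parts of $S_jY(t_j)$ and $X(t_j)\tilde S_j$ have mean zero,
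and by \eqref{eq:kinetic},
\[
\sum_j\int_{t_j}^{t_{j+1}}\E\big(|X(\tau)-X(t_j)|+|Y(\tau)-Y(t_j)|\big)d\tau
\le N\ell^{1/2}+\ell\,\E U_{0,T}.
\]
Letting $\ell\to0$ we arrive at
\begin{equation}\label{eq:product}
\E\int_{x,r}\big((XY)(t)-(XY)(0)\big)\le
\E\int_0^t\!\int_{x,r}\big(\alpha Y-X\tilde\alpha-\theta\cdot\tilde\theta\big)\,d\tau .
\end{equation}

\emph{Step 3: the cancellation.} Let $K_\eps=\varrho_\eps*\varrho_\eps$ and
$\kappa_\delta=\rho_\delta*\rho_\delta$. Replacing $\tilde\chi$ by $\tilde\chi-1$
does not change $\tilde\alpha$ or $\tilde\theta$. Writing out the convolutions, we
see that the integral over $(x,r)$ on the right of \eqref{eq:product} equals
\[
\int_{y,\tilde y,k,l}\chi(y,k)\,(1-\tilde\chi(\tilde y,l))\,\kappa_\delta(k-l)\,
G(y-\tilde y,k,l),
\]
where
\begin{align*}
G&=\Big(\frac12\Psi_\nu'(k)+\frac12\tilde\Psi_{\tilde\nu}'(l)
-\sigma'(k)\tilde\sigma'(l)\Big)\Delta K_\eps+(f'(k)-f'(l))\cdot\nabla K_\eps\\
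&=\frac12\big(\nu+\tilde\nu+|\sigma'(k)-\tilde\sigma'(l)|^2\big)\Delta K_\eps
+(f'(k)-f'(l))\cdot\nabla K_\eps .
\end{align*}
By \eqref{eq:kernel}, $|G(\cdot,k,k)|\le N(d)\Lambda\eps^{-2}K_\eps$ for $|k|\le M$.
Set
\[
E_\eps(u,\tu;t):=\E\int_{y,\tilde y}K_\eps(y-\tilde y)\,
\big(u(t,y)-\tu(t,\tilde y)\big)^+ .
\]
We let $\delta\to0$ in \eqref{eq:product}. Dominated convergence gives
\[
E_\eps(u,\tu;t)\le E_\eps(u,\tu;0)
+N(d)\Lambda\eps^{-2}\int_0^tE_\eps(u,\tu;\tau)\,d\tau ,
\]
and therefore
\begin{equation}\label{eq:gronwall}
E_\eps(u,\tu;t)\le\exp\big(N(d)\,t\Lambda\eps^{-2}\big)\,E_\eps(u,\tu;0).
\end{equation}

If $\Lambda=0$, we let $\eps\to0$ and obtain (i). For (ii) we may thus assume that
$t\Lambda>0$, and we choose $\eps=\sqrt{t\Lambda}$. By the triangle inequality,
\[
\E\|u(t)-\tu(t)\|_{L_1}\le E_\eps(u,\tu;t)+E_\eps(\tu,u;t)+2E_\eps(\tu,\tu;t).
\]
We apply \eqref{eq:gronwall} to the three pairs. For the last pair, $\Lambda$ is
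replaced by $2\tilde\nu\le2\Lambda$. At time zero each term is at most
$N(d)\omega_\xi(\eps)$, because $\omega_\xi(R\eps)\le(1+R)\omega_\xi(\eps)$ for all
$R>0$ and the kernel decays exponentially. This proves (ii).
\end{proof}

\section{Approximations}\label{sec:approx}

We construct an entropy solution by vanishing viscosity. As in \cite{DG20}, the
stability estimate shows that the approximations form a Cauchy family, so that no
compactness argument is required.

\begin{proposition}\label{prop:existence}
Let $|\xi|\le M$ and $\nu\in[0,1]$. Then $\cP_\nu(\sigma,\xi)$ has an entropy
solution that is bounded by $M$.
\end{proposition}

\begin{proof}
After changing $f$ and $\sigma$ outside $[-M,M]$, we may assume that $f'$ and
$\sigma'$ are bounded.

Let $\nu>0$. We look for $u$ in the form $\la\xi,1\ra+v$, and we take $V=\dot L_2$,
$H=\dot W^{-1}_2$ and
\[
A(v)=\frac12\Delta\Psi_\nu(u)-\nabla\cdot f(u),\qquad B(v)=-\nabla\sigma(u).
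\]
These maps are Lipschitz. By \eqref{eq:parseval} and \eqref{eq:Gamma}, the left-hand
side of the condition in (E) is at most
\[
-\nu\|v-\tilde v\|^2-\int_{\T^d}\Gamma(u,\tu)\,dx
+N\|v-\tilde v\|\,\|v-\tilde v\|_{-1}.
\]
Since $\Gamma\ge0$, (E) provides a solution $u_\nu\in L_2(\Omega_T;L_2)$ which is
continuous in $W^{-1}_2$. For every $k$, the coefficients in
Remark~\ref{rem:linearise} are bounded and satisfy $a-c^2\ge\nu$. So
\eqref{eq:structure} holds with $b_0=0$ and $c_0=0$. Lemma~\ref{lem:kato} (a),
applied to $u_\nu-M$ and $-M-u_\nu$, shows that $u_\nu$ is bounded by $M$. By
Remark~\ref{rem:linearise} it is an entropy solution.

By Theorem~\ref{thm:stab} (ii),
\[
\sup_{t\le T}\E\|u_\nu(t)-u_{\tilde\nu}(t)\|_{L_1}
\le N\omega_\xi\big(\sqrt{T(\nu+\tilde\nu)}\big).
\]
In view of the uniform bound, $u_\nu(t)$ converges in $L_2(\Omega;L_2)$ as
$\nu\to0$, uniformly in $t$. By the equation and Doob's inequality, $u_\nu$ also
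converges in $L_2(\Omega;C([0,T];W^{-2}_2))$. The limit is adapted and bounded by
$M$ at all times, hence continuous in $W^{-1}_2$. All terms in
Definitions~\ref{def:weak} and~\ref{def:entropy} converge in $L_2(\Omega)$, so the
limit is an entropy solution of $\cP_0(\sigma,\xi)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Steps 1 to 3, $u$ is a weak solution of \eqref{eq:ito} bounded by $M$.

\emph{Step 1: every level $k$ with $\sigma''(k)\ne0$ is admissible.} Let $a,b,c$ be
as in Remark~\ref{rem:linearise} with $\nu=0$, regarded as functions of the real
variable $w$. By \eqref{eq:variance},
\[
\lim_{w\to0}\frac{a-c^2}{w^2}
=\frac{|\sigma''(k)|^2}2\int_0^1\!\int_0^1(\theta-\theta')^2\,d\theta\,d\theta'
=\frac{|\sigma''(k)|^2}{12}>0 .
\]
For $w\ne0$ we have $a-c^2>0$, because $\sigma'$ is strictly monotone near $k$. By
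continuity there is $\kappa>0$ such that $a-c^2\ge\kappa w^2$ for $|w|\le M+|k|$. On
the same range,
\[
|b-f'(k)|^2+|c-\sigma'(k)|^2\le Nw^2 .
\]
Thus \eqref{eq:structure} holds with $b_0=f'(k)$, $c_0=\sigma'(k)$ and $K=N/\kappa$.
By Remark~\ref{rem:linearise}, $k$ is admissible.

\emph{Step 2: if $k_1<k_2$ are admissible and $f,\sigma$ are affine on $[k_1,k_2]$,
then every $k\in(k_1,k_2)$ is admissible.} Let $b_0$ and $c_0$ be the slopes of $f$
and $\sigma$ on this interval. Then $\Psi$ is affine there with slope $c_0^2$. For
$k\in[k_1,k_2]$ put $z_k=(u-k)^+-(u-k_2)^+$. By the definition of $m^k$,
\begin{equation}\label{eq:zk}
\la z_k(t)-z_k(s),\phi\ra=I^0_{s,t}(z_k;\phi)+m^{k_2}_{s,t}(\phi)-m^k_{s,t}(\phi).
\end{equation}
Let $Z=\varrho_\eps*z_{k_1}$ and fix $x\in\T^d$. By \eqref{eq:zk} and
Remark~\ref{rem:m}, $Z(\cdot,x)$ has a modification which is a semimartingale with
\[
dZ=\Big(\frac12c_0^2\Delta Z-b_0\cdot\nabla Z\Big)dt-c_0\nabla Z\cdot d\beta+dm_2-dm_1,
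\]
where $m_i(t)=m^{k_i}_{0,t}(\varrho_\eps(x-\cdot))$ is non-decreasing. We apply
It\^o's formula to $\eta(Z)$, where $\eta$ is smooth and $0\le\eta'\le1$. The
contribution of $m_2-m_1$ on $(s,t]$, including the jumps, is at most
$m_2(t)-m_2(s)$. Moreover
$\eta'(Z)\Delta Z+\eta''(Z)|\nabla Z|^2=\Delta\eta(Z)$. Multiplying by
$\phi(x)\ge0$ and integrating in $x$, we get
\[
\la\eta(Z(t))-\eta(Z(s)),\phi\ra\le I^0_{s,t}(\eta(Z);\phi)
+m^{k_2}_{s,t}(\varrho_\eps*\phi).
\]
Now let $\eps\to0$, and then let $\eta(r)\to(r-(k-k_1))^+$ uniformly. Since
$(z_{k_1}-(k-k_1))^+=z_k$, it follows that
\[
\la z_k(t)-z_k(s),\phi\ra\le I^0_{s,t}(z_k;\phi)+m^{k_2}_{s,t}(\phi).
\]
Comparison with \eqref{eq:zk} gives $m^k_{s,t}(\phi)\ge0$.

\emph{Step 3: (i) implies (ii).} By Remark~\ref{rem:m}, the levels that are not
admissible form a bounded open set. Suppose that it is not empty, and let
$(k_1,k_2)$ be one of its components. Then $k_1$ and $k_2$ are admissible. By
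Step~1, $\sigma''=0$ on $(k_1,k_2)$, so by (i) both $\sigma$ and $f$ are affine on
$[k_1,k_2]$. This contradicts Step~2.

\emph{Step 4: (ii) implies (iii) and \eqref{eq:contraction}.} This follows from
Proposition~\ref{prop:existence} and Theorem~\ref{thm:stab} (i).

\emph{Step 5: (iii) implies (i).} Suppose that $\sigma$ is affine with slope $c_0$
on $[k_1,k_2]$ and that some component of $f$, say $f^1$, is not affine there. Let
$p$ be the slope of the chord of $f^1$ over $[k_1,k_2]$, and choose $k\in(k_1,k_2)$
such that
\[
q:=f^1(k_2)-f^1(k)-p\,(k_2-k)\ne0 .
\]
Let $h_0$ be the indicator of $\{x\in\T^d:0<x_1<1/2\}$, let $b_0=pe_1$, and set
\[
h(t,x)=h_0(x-b_0t-c_0\beta(t)),\qquad u=k_1+(k_2-k_1)h .
\]
It\^o's formula, applied to the translates of $\phi$, gives
$\la h(t)-h_0,\phi\ra=I^0_{0,t}(h;\phi)$. The process $u$ takes only the values
$k_1,k_2$ and depends on $x$ only through $x_1$. Hence it is a weak solution of
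\eqref{eq:ito}, and
\[
m^k_{0,t}(\phi)=q\int_0^t\la h(\tau),\D_{x_1}\phi\ra\,d\tau .
\]
Choose $\phi\ge0$ with $q\la h_0,\D_{x_1}\phi\ra<0$. Then $t^{-1}m^k_{0,t}(\phi)$
has a negative limit as $t\to0$, almost surely. So $u$ is not an entropy solution,
and Proposition~\ref{prop:existence} provides a second weak solution with the same
initial condition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:selection}]
Condition (i) also holds for $\lambda\sigma$. Hence $u^\lambda$ is the entropy
solution of Proposition~\ref{prop:existence}, and it is bounded by $M$. The
Kru\v{z}kov solution is bounded by $M$ and belongs to $C([0,T];L_1)$, so it is an
entropy solution of $\cP_0(0,\xi)$. The claim follows from
Theorem~\ref{thm:stab} (ii).
\end{proof}

\section{Irregular and random fluxes}\label{sec:1d}

In one dimension, the coercivity expressed by \eqref{eq:Gamma} can be combined with
exponential weights. This allows us to treat
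\begin{equation}\label{eq:1d}
du=\Big(\frac12\D_{xx}\Psi(u)-\D_xf(\omega,t,x,u)\Big)dt-\D_x\sigma(u)\,d\beta(t),
\qquad u(0)=\xi,
\end{equation}
without any regularity of $f$ in $(\omega,t,x)$. In the absence of noise, even a
single jump of $f$ in $x$ can give rise to many inequivalent notions of entropy
solution \cite{AKR11}. Linear transport noise does not help against random fluxes,
because a flux that moves with the noise cancels its effect, as observed in
\cite{FGP10}.

\begin{assumption}\label{as:1d}
We have $d=1$, and $\sigma\in C^1(\R)$ is not affine on any subinterval of $[0,1]$
of positive length. The function $f:\Omega_T\times\T\times[0,1]\to\R$ is measurable,
Lipschitz in its last variable $r$ with a deterministic constant $L$, and vanishes
for $r\in\{0,1\}$. The initial condition is $\cF_0$-measurable with values in
$[0,1]$.
\end{assumption}

Weak solutions are understood as in Definition~\ref{def:weak}, and we suppress the
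arguments $(\omega,t,x)$ of $f$.

\begin{theorem}\label{thm:1d}
Under Assumption~\ref{as:1d}, equation \eqref{eq:1d} has exactly one weak solution
with values in $[0,1]$.
\end{theorem}

\begin{proof}
\emph{Step 1: a stability estimate.} Let $u$ and $\tu$ be weak solutions with values
in $[0,1]$ and the same initial condition, with $\Psi$ replaced by $\Psi_\nu$ and
$\Psi_{\tilde\nu}$ respectively. Define a $W^{-1}_2$-valued process $Z$ by $Z(0)=0$ and
\[
dZ=\Big(\frac12\D_x\big(\Psi_\nu(u)-\Psi_{\tilde\nu}(\tu)\big)-\big(f(u)-f(\tu)\big)\Big)dt
-\big(\sigma(u)-\sigma(\tu)\big)\,d\beta .
\]
Then $\D_xZ=u-\tu$. Consequently $Z\in L_2(\Omega_T;W^1_2)$ and
$|Z-\la Z,1\ra|\le1$. For convex $\eta\in C^2(\R)$ with bounded $\eta''$, (I) and
\eqref{eq:Gamma} show that $\la\eta(Z),1\ra$ is the sum of a martingale and an
absolutely continuous process whose derivative is at most
\begin{equation}\label{eq:drift}
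\int_\T\Big(-\frac12\eta''(Z)\,\Gamma(u,\tu)+L|\eta'(Z)|\,|u-\tu|
+(\nu+\tilde\nu)\,\eta''(Z)\Big)dx .
\end{equation}
The function $\Gamma$ is continuous on $[0,1]^2$ and positive off the diagonal.
Therefore
\[
\vartheta(\lambda):=\max_{r,\tilde r\in[0,1]}
\Big(L|r-\tilde r|-\frac\lambda2\Gamma(r,\tilde r)\Big)\downarrow0
\quad\text{as }\lambda\to\infty .
\]
We take $\eta(r)=\cosh(\lambda r)$. This is permitted up to the first time at which
$|\la Z,1\ra|$ reaches a given value $R$, since $Z$ is bounded until then. As
$|\eta'|\le\lambda\eta$ and $\eta''=\lambda^2\eta$, the expression \eqref{eq:drift}
is at most
$\lambda(\vartheta(\lambda)+\lambda(\nu+\tilde\nu))\la\eta(Z),1\ra$. Gronwall's
lemma, and Fatou's lemma as $R\to\infty$, give
\[
\E\la\cosh(\lambda Z(t)),1\ra
\le\exp\big(\lambda T(\vartheta(\lambda)+\lambda(\nu+\tilde\nu))\big).
\]
By Jensen's inequality we conclude that, for all $\lambda>0$,
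\begin{equation}\label{eq:Z}
\sup_{t\le T}\E\|Z(t)\|_{L_1}
\le\lambda^{-1}\log2+T\vartheta(\lambda)+T\lambda(\nu+\tilde\nu).
\end{equation}
If $\nu=\tilde\nu=0$, we let $\lambda\to\infty$ and obtain $Z=0$. This proves
uniqueness.

\emph{Step 2: existence.} Extend $f$ by zero to $r\notin[0,1]$, and change $\sigma$
outside $[0,1]$ so that $\sigma'$ is bounded. For $\nu>0$, (E) yields a solution
$u_\nu$ by the computation in the proof of Proposition~\ref{prop:existence}. For
$k\in\{0,1\}$, the processes $\pm(u_\nu-k)$ solve \eqref{eq:linear} with $a,c$ as in
Remark~\ref{rem:linearise} and $b=1_{u_\nu\ne k}f(u_\nu)/(u_\nu-k)$. These
coefficients are bounded and $a-c^2\ge\nu$. By Lemma~\ref{lem:kato} (a), $u_\nu$
takes values in $[0,1]$.

We apply Step~1 to $u_\nu$ and $u_{\tilde\nu}$. The choice $\eta(r)=r^2$ in
\eqref{eq:drift} gives
\[
\E\int_0^T\!\int_\T\Gamma(u_\nu,u_{\tilde\nu})\,dx\,dt
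\le2LT\sup_{t\le T}\E\|Z(t)\|_{L_1}+2T(\nu+\tilde\nu).
\]
By \eqref{eq:Z}, the right-hand side tends to zero as $\nu,\tilde\nu\to0$. Since
$\Gamma$ is positive off the diagonal, the bounded family $(u_\nu)$ is Cauchy in
measure, and hence in $L_2(\Omega_T;L_2)$. By the equation it also converges in
$L_2(\Omega;C([0,T];W^{-2}_2))$. Its limit is a weak solution of \eqref{eq:1d} with
values in $[0,1]$.
\end{proof}

\end{document}
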